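# Parallel Set Balancing with Linear Work and Optimal Discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $m$ subsets of $[n]$ of size at most $s$, the set balancing problem asks for a two-coloring of $[n]$ that splits every set nearly evenly. Ghaffari and Grunau [STOC'24] achieve discrepancy $O(\sqrt{s\log m})$ deterministically, with polylogarithmic depth and $N\operatorname{poly}(\log N)$ work, where $N$ is the input size. We improve both the work and the discrepancy, keeping polylogarithmic depth.

First, we achieve discrepancy $\sqrt{2s\ln(3m)}$ with $O(N)$ work. More generally, we show that every pessimistic estimator that is a sum of nonnegative products can be rounded with $O(N)$ work, losing only a factor $1+1/\operatorname{poly}(\log N)$. This covers the Chernoff, Hoeffding and Bernstein bounds.

Second, we go below the Chernoff bound. We achieve the optimal discrepancy $O(\sqrt{\min(s,m)\log(2+m/s)})$, which includes Spencer's bound, with $O(N)+m^\omega\operatorname{poly}(\log N)$ work. Here $\omega$ is any constant above the matrix multiplication exponent.

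## 1 Introduction

Sequentially, an argument by Chernoff bounds and a union bound can be derandomized at no asymptotic cost. This paper shows that the same holds in parallel. For the standard test problem of the area, it also shows that a deterministic parallel algorithm can do better than independent random choices.

**Set balancing.** The input is a family $S_1,\dots,S_m\subseteq[n]$ with $|S_i|\le s$. The *discrepancy* of $\chi\in\{-1,1\}^n$ is $\max_i|\sum_{j\in S_i}\chi_j|$. In the weighted version, the input is a matrix $A\in\mathbb R^{m\times n}$ with rows $a_i$, and we want each $|\langle a_i,\chi\rangle|$ to be small. We write $N=n+m+\mathrm{nnz}(A)$. Hoeffding's inequality gives discrepancy $\sqrt{2s\ln(2m)}$, and conditional expectations find such a coloring sequentially [Spe77, Rag86].

**Parallel model and input format.** We use the work-depth model with concurrent reads. Words have $\Theta(\log N)$ bits and support the usual integer and bitwise operations. As in [GG24], inputs may be real and we do not track precision: arithmetic, comparisons, square roots, $\exp$ and $\ln$ on reals have unit cost. We never pack data into a real number.

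Matrices are given in *sorted form*. The entries are listed once in row-major order and once grouped by increasing column, and the two copies of each entry are linked. Linear-work results need a convention of this kind, because deterministic parallel integer sorting is not known to take linear work. For example, [GJ26] assumes linked, though unsorted, adjacency arrays. An arbitrary list of entries can be converted with $O(N\log\log N)$ work using concurrent writes [BDH+91].

### 1.1 State of the art

1. **Chernoff bounds in parallel.** The algorithms of [MNN89, BR89] use polynomial work and lose a factor $s^{\varepsilon}$ in discrepancy. This loss was removed in [MRS01, Har19], with large polynomial work. Ghaffari, Grunau and Rozhoň [GGR23] obtained near-linear work with an additive loss of $s/\operatorname{poly}(\log N)$. Ghaffari and Grunau [GG24] then obtained discrepancy $O(\sqrt{s\log m})$ with $N\operatorname{poly}(\log N)$ work, and extended this to weighted set balancing and lattice approximation. To our knowledge these are still the best bounds. They are used, for instance, in [GH25].

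2. **Linear-work derandomization.** Following [GG25], Ghaffari and Jiang [GJ26] and Hutton and Melrod [HM26] gave deterministic linear-work algorithms for maximal independent set and graph coloring. The sampling theorem of [GJ26] satisfies a weighted 99% of its constraints. Set balancing requires all constraints to hold, and hence needs exponential tails.

3. **Below the Chernoff bound.** Spencer [Spe85] proved the bound $O(\sqrt{n\log(2m/n)})$ for $m\ge n$. It is attained by randomized [Ban10, LM12, JSS23] and deterministic [BS13, LRR17] algorithms. The case $m=O(n)$ also follows from the recent algorithms for the Komlós problem [GFL26, Li26, AC26]. All of these are presented as sequential algorithms. We know of no earlier deterministic algorithm that attains Spencer's bound with polylogarithmic depth and polynomial work.

### 1.2 Our results

Our first theorem removes the polylogarithmic work overhead of [GG24] and matches the leading constant of Hoeffding's bound.

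**Theorem 1.1.** *There is a deterministic algorithm with $O(N)$ work and $\operatorname{poly}(\log N)$ depth that, given $A\in\mathbb R^{m\times n}$, computes $\chi\in\{-1,1\}^n$ such that*
$$|\langle a_i,\chi\rangle|\le\|a_i\|_2\sqrt{2\ln(3m)}\qquad\text{for all }i.$$
*In particular, each set $S_i$ of a set system has discrepancy at most $\sqrt{2|S_i|\ln(3m)}$.*

**Lattice approximation.** For rounding a fractional point we obtain Bernstein's bound. When $a_{ij}\in[0,1]$, the variance below is at most the mean $\langle a_i,p\rangle$ used in [GG24].

**Theorem 1.2.** *Given $A\in[-1,1]^{m\times n}$ and $p\in[0,1]^n$, let $\sigma_i^2=\sum_ja_{ij}^2p_j(1-p_j)$. With $O(N)$ work and $\operatorname{poly}(\log N)$ depth, one can deterministically compute $q\in\{0,1\}^n$ such that*
$$|\langle a_i,q-p\rangle|\le\sigma_i\sqrt{2\ln(3m)}+\tfrac13\ln(3m)\qquad\text{for all }i.$$

**Product estimators.** Both theorems follow from a parallel version of Raghavan's method of pessimistic estimators.

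**Theorem 1.3.** *Let*
$$\Phi(q)=\sum_{i=1}^mw_i\prod_{j\in S_i}f_{ij}(q_j),\qquad w_i\ge0,\quad f_{ij}:\{0,1\}\to\mathbb R_{\ge0},$$
*and let $N=n+m+\sum_i|S_i|$. Let $\mathbb E\Phi$ be its expectation under independent bits with means $p_1,\dots,p_n$. For $1/\operatorname{poly}(\log N)\le\varepsilon\le1$, a deterministic algorithm with $O(N)$ work and $\operatorname{poly}(\log N)$ depth computes $q\in\{0,1\}^n$ with $\Phi(q)\le(1+\varepsilon)\mathbb E\Phi$. It sets $q_j=p_j$ whenever $p_j$ is integral.*

**Optimal discrepancy.** Fix any $\omega>2$ such that $k\times k$ matrices can be multiplied with $O(k^\omega)$ work and $O(\log k)$ depth. Every constant above the matrix multiplication exponent qualifies, so the recent bound of $9/4$ [Ope26, Pas26] allows $\omega=2.251$.

**Theorem 1.4.** *Let $A\in[-1,1]^{m\times n}$ satisfy $\|a_i\|_2^2\le s$ for all $i$, where $s\ge1$. A deterministic algorithm with $O(N)+m^\omega\operatorname{poly}(\log N)$ work and $\operatorname{poly}(\log N)$ depth computes $\chi\in\{-1,1\}^n$ with*
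$$\|A\chi\|_\infty=O\Big(\sqrt{\min(s,m)\,\log(2+m/s)}\Big).$$

For $s\ge\log m$, this discrepancy is optimal up to a constant, since Spencer's bound is tight on $\min(s,m)$ elements. For $s=\Theta(m)$ it is $O(\sqrt s)$.

**What remains open.** Fix $\delta>0$. We obtain optimal discrepancy and linear work simultaneously when $s\le m^{1-\delta}$, by Theorem 1.1, and when $N\ge m^{\omega+\delta}$, by Theorem 1.4. We do not obtain both in the range between. If all sets have size $s$, that range is $m^{1-o(1)}\le s\le m^{1.25+o(1)}$, and our work there is $O(N^{1.13})$.

### 1.3 Method overview

For fair signs, each term of an estimator has the form $w_i\prod_j(1+c_{ij}x_j)$. We call this term a *row*, and we call $\sum_j|c_{ij}|$ its *mass*.

**Rows of small mass.** Suppose all masses are polylogarithmic. We walk from the center of the cube to a corner in small steps. Over one step the estimator is nearly quadratic, so pairwise independence suffices to choose the step. This gives near-linear work. Walks of this kind appear in [GGR23], and square-root measures of their progress appear in [CHHL19].

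**Removing the overhead.** We color the variables with polylogarithmically many colors and fix one color at a time, as in [GG25, GJ26]. Within one color, most rows are nearly linear and can be handled greedily. The coloring ensures that the exceptions contain only a small fraction of the *entries*, whatever their weights. We can therefore afford the near-linear algorithm on all the exceptions.

**Arbitrary rows.** We use the idea of [GG24] of tying variables together by fixing their relative signs, but we tie them in pairs along a binary tree. Choosing the relative signs is again a product problem, and its coefficients are products of two old ones. An exact invariant keeps its masses small. A row with $k$ entries contributes only $k-1$ entries over all levels of the tree.

**Beating the Chernoff bound.** Following Lovett and Meka [LM12], we walk while holding the few rows of large discrepancy in place. Theorem 1.3 chooses steps that move almost all coordinates at once, so polylogarithmically many steps suffice.

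## 2 Preliminaries: notation and tools

**Notation.** We write $\|\cdot\|$ for the Euclidean norm, and $\psi(x)=\sqrt{1-x^2}$. A *product instance* is a function
$$\Phi(x)=\sum_iw_i\prod_j(1+c_{ij}x_j),\qquad w_i\ge0,\quad |c_{ij}|\le1,$$
with a sparse coefficient matrix. Its *weight* is $W=\sum_iw_i$. Its *size* $N'$ counts rows, variables and stored entries.

In Sections 2–4, all instances have size $O(N)$, and we may assume that $N$ exceeds a suitable constant. "Polylogarithmic" refers to $N$. A routine is *linear* if it has $O(N'+N^{o(1)})$ work and polylogarithmic depth. We make only polylogarithmically many calls to such routines, so the additive terms total $o(N)$.

### 2.1 Sorting and dyadic runs

Prefix sums give linear routines for sums and products over segments. They also let us delete and renumber rows or columns while keeping the sorted form.

Stable sorting by $\kappa$ keys is linear for polylogarithmic $\kappa$. Cut the array into segments of length $\kappa$, count the keys sequentially in each segment, take prefix sums of the counts, and place the items in a second scan.

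Number the variables from $0$. An *$\ell$-block* is an interval $[t2^\ell,(t+1)2^\ell)$. An *$\ell$-run* of a sorted list of variables is a nonempty intersection of the list with an $\ell$-block. The *gap* between consecutive elements of the list has *level* $\ell$ if the highest bit in which they differ is bit $\ell$.

To pass from $\ell$-runs to $(\ell+1)$-runs, we join the two runs next to each gap of level $\ell$. All other runs stay as they are. Thus a list of length $k$ undergoes $k-1$ joins in total.

Levels can be read from a table of size $O(n)$, and the gaps can then be sorted by level. Each end of a run stores a pointer to the other end and the run's data. A join therefore takes constant time.

### 2.2 Two elementary lemmas

The first lemma is a form of Luby's pairwise derandomization [Lub88].

**Lemma 2.1.** *Given vectors $\beta_i\in\mathbb R^n$ with weights $v_i\ge0$ and a vector $b$, of total size $N'$, we can find $g\in\{-1,1\}^n$ with*
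$$\sum_iv_i\langle\beta_i,g\rangle^2\le\sum_iv_i\|\beta_i\|^2\qquad\text{and}\qquad\langle b,g\rangle\le0,$$
*using $N'\operatorname{poly}(\log N)$ work and polylogarithmic depth.*

*Proof.* Impose $g_{2k+1}=y_kg_{2k}$, where the sign $y_k$ satisfies $y_k\sum_iv_i\beta_{i,2k}\beta_{i,2k+1}\le0$. The new coefficients are $\beta_{i,2k}+y_k\beta_{i,2k+1}$. Neither $\sum_iv_i\|\beta_i\|^2$ nor the number of entries increases. Repeat until one variable remains, and choose its sign so that $\langle b,g\rangle\le0$. ∎

**Lemma 2.2.** *If $|x|<1$ and $|\tau|\le1/3$, then $x'=x+\tau(1-x^2)$ lies in $(-1,1)$, and*
$$\psi(x')\le\psi(x)\,(1-\tau x-\tau^2/4).$$

*Proof.* We have $1\pm x'=(1\pm x)(1\pm\tau(1\mp x))>0$. Multiplying the two identities gives $\psi(x')=\psi(x)\sqrt{a^2-\tau^2}$, where $a=1-\tau x\in(0,2)$. Now use $\sqrt{a^2-\tau^2}\le a-\tau^2/(2a)$. ∎

## 3 Warm-up: near-linear work for rows of small mass

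**Lemma 3.1.** *There is an absolute constant $C$ such that the following holds for $L\ge1$ and $0<\varepsilon\le1$. Given a product instance whose rows have mass at most $L$, we can find $y\in\{-1,1\}^n$ with $\Phi(y)\le(1+\varepsilon)W$. The depth is at most $(L\log N/\varepsilon)^C$ and the work is at most $N'(L\log N/\varepsilon)^C$.*

*Proof.* The case $W=0$ is trivial, so normalize to $W=1$. Set
$$\Gamma=\ln\frac{1000n}{\varepsilon^2},\qquad \gamma=\frac{\varepsilon}{400L^3\Gamma},\qquad T=\Big\lceil\frac{4\Gamma}{\gamma^2}\Big\rceil,\qquad \kappa_t=\frac{\varepsilon}{10n}\Big(1-\frac{\gamma^2}4\Big)^{-t}.$$
Starting from $y=0$, we take $T$ steps $y_j\leftarrow y_j+\gamma(1-y_j^2)g_j$ with $g\in\{-1,1\}^n$. After $t$ steps, the potential is
$$\Pi_t=\Phi(y)+\kappa_t\sum_j\psi(y_j).$$

**One step.** Let $v_i$ be the current value of row $i$. The step multiplies it by $\prod_j(1+\beta_{ij}g_j)$, where
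$$\beta_{ij}=\frac{\gamma c_{ij}(1-y_j^2)}{1+c_{ij}y_j}.$$
Since $1+c_{ij}y_j\ge1-|y_j|$, we have $\|\beta_i\|_1\le\nu:=2\gamma L\le1$. The terms of degree $k$ in the product have total absolute value at most $\nu^k/k!$. Hence
$$\prod_j(1+\beta_{ij}g_j)\le1+\langle\beta_i,g\rangle+\tfrac12\big(\langle\beta_i,g\rangle^2-\|\beta_i\|^2\big)+\nu^3.$$
By Lemma 2.2, the second part of the new potential is at most $\kappa_t\sum_j\psi(y_j)$ plus an explicit linear form in $g$. Apply Lemma 2.1, with $b$ collecting all the linear terms. This gives $\Pi_{t+1}\le(1+\nu^3)\Pi_t$.

**The end of the walk.** We have $\Pi_0=1+\varepsilon/10$ and $T\nu^3\le\varepsilon/10$, so $\Pi_T\le e^{\varepsilon/5}\le2$. Also $\kappa_T\ge100/\varepsilon$. Therefore
$$\sum_j(1-|y_j|)\le\sum_j\psi(y_j)\le\varepsilon/50.$$
Round each $y_j$ to its nearest sign. If this increases a factor $1+c_{ij}y_j$, then that factor was at least $1$, and it increases by at most $1-|y_j|$. So each row grows by a factor of at most $e^{\varepsilon/50}$. The final value is at most $e^{\varepsilon/5+\varepsilon/50}\le1+\varepsilon$.

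The cost is that of $T$ calls to Lemma 2.1. ∎

## 4 Product estimators in linear work

We prove Theorem 1.3 in three stages: small masses, arbitrary masses, and arbitrary probabilities.

### 4.1 Rows of small mass

**Lemma 4.1.** *If $L$ and $1/\varepsilon$ are polylogarithmic, a linear routine achieves the guarantee of Lemma 3.1.*

We first prove a coloring lemma and then return to Lemma 4.1. The lemma is a variant of the defective coloring of [GJ26], for a union of cliques whose edges we cannot afford to list. Word packing is also used in [GJ26], and charging a constraint to a single bit of a seed is used in [HM26].

**Lemma 4.2.** *Let $K$ be polylogarithmic. Suppose we are given sorted lists of at most $K$ variables each, of total size $N'$. A linear routine colors the variables with polylogarithmically many colors so that the lists together contain at most $N'/K$ monochromatic pairs.*

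*Proof.* Let $Q$ be a power of two with $Q=\Theta(\sqrt{\log N})$. We describe a linear pass that uses $Q$ colors and leaves at most a $1/Q$ fraction of the pairs monochromatic. After a pass, we split the lists by color and repeat. There are at most $N'K$ pairs initially, so $O(1)$ passes suffice. The final color of a variable is the tuple of its colors.

**Choosing the colors.** Colors are strings of $\log_2Q$ bits. Variable $j$ receives the color
$$\pi(j)=\bigoplus_{\ell:\ \text{bit }\ell\text{ of }j\text{ is }1}r_\ell.$$
Choose $r_0,r_1,\dots$ in order. Given the earlier choices, a pair whose highest differing bit is $\ell$ is monochromatic for exactly one value of $r_\ell$. We choose the value that makes the fewest such pairs monochromatic. This is at most a $1/Q$ fraction of them.

**Counting in linear work.** Before choosing $r_\ell$, we hold a table of $\pi$ on $[0,2^\ell)$. Extending this table by doubling costs $O(n)$ in total.

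For each $\ell$-run, with first element $j_0$, we also hold the histogram of the values $\pi(j)\oplus\pi(j_0)$ over the run. It depends only on $r_0,\dots,r_{\ell-1}$. It occupies $O(Q\log\log N)=o(\log N)$ bits.

Consider a gap of level $\ell$ between runs with first elements $j_0$ and $j_0'$. We have
$$\pi(j_0)\oplus\pi(j_0')=r_\ell\oplus\pi(j_0\oplus j_0'\oplus2^\ell),$$
and the last term is in the table. That term and the two histograms determine, for all $Q$ choices of $r_\ell$, the number of monochromatic pairs between the two runs. One lookup in a precomputed table of size $N^{o(1)}$ returns these $Q$ counts packed into a word. We use fields wide enough to hold $QK^2$.

Add these words in groups of $Q$, then unpack and add the group totals. For $G$ gaps this takes $O(G+Q)$ work. Once $r_\ell$ is chosen, another lookup gives the histogram of each joined run. Every gap is handled at just one level, so the pass is linear. ∎

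*Proof of Lemma 4.1.* Set $\theta=\varepsilon/(4L)$ and $K=\lceil(L/\theta)(L\log N/\theta^2)^C\rceil$. Cut each row into consecutive chunks of $K$ entries, the last possibly shorter. Apply Lemma 4.2 to the chunks.

The *cell* $(i,t)$ consists of the entries of row $i$ that have color $t$. Let $\mu_{it}$ be its mass and $F_{it}(y)$ the product of its factors. A cell is *heavy* if it has at least two entries and $\mu_{it}>\theta$. Otherwise it is *light*.

**Heavy cells contain few entries.** Call an entry *crowded* if its color occurs again in its chunk. There are at most $2N'/K$ crowded entries.

In a row of length at most $K$, every entry of a heavy cell is crowded. A row of length $k>K$ has at most $L/\theta$ heavy cells, each with at most $\lceil k/K\rceil\le2k/K$ uncrowded entries. Thus heavy cells contain at most $4LN'/(\theta K)$ entries in total.

**Processing one color.** We fix the colors in increasing order. At color $t$, put
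$$v_i=w_i\prod_{t'<t}F_{it'}(y)\prod_{t'>t}(1+2\theta\mu_{it'}).$$
We will fix the variables of color $t$ so that
$$\sum_iv_iF_{it}(y)\le\sum_iv_i(1+2\theta\mu_{it}).\tag{1}$$
These inequalities telescope to $\Phi(y)\le e^{2\theta L}W\le(1+\varepsilon)W$.

A light cell satisfies
$$F_{it}(y)\le1+\sum_{j\in(i,t)}c_{ij}y_j+\theta\mu_{it}.\tag{2}$$
This is immediate for a single entry. When $\mu_{it}\le\theta$, it follows from $1+u\le e^u\le1+u+u^2$ for $|u|\le1$.

For each variable $j$ of color $t$, let $b_j=\sum v_ic_{ij}$, summed over the light cells containing $j$. If $j$ lies in no heavy cell, choose $y_j$ with $b_jy_j\le0$.

For the other variables, apply Lemma 3.1 with accuracy $\theta^2$. Its input consists of the heavy cells, with weights $v_i$, and the one-entry rows $|b_j|+b_jy_j$ for these variables. We obtain
$$\sum_{\rm heavy}v_iF_{it}(y)+\sum_jb_jy_j\le(1+\theta^2)\sum_{\rm heavy}v_i+\theta^2\sum_{\rm light}v_i\mu_{it}.$$
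Heavy cells have $\theta^2\le\theta\mu_{it}$. Combining this inequality with (2) proves (1).

**Work and depth.** Stably sort both entry arrays by color. This makes each cell, and each column of a given color, contiguous. We update $v_i$ only at nonempty cells, so the work outside Lemma 3.1 is linear.

The calls to Lemma 3.1 have total size $O(LN'/(\theta K))$. By the choice of $K$, their total work is $O(N')$. There are polylogarithmically many colors, so the depth is polylogarithmic. ∎

### 4.2 Rows of arbitrary mass

**Lemma 4.3.** *Let $0<\varepsilon\le1$, with $1/\varepsilon$ polylogarithmic. For every product instance, a linear routine finds $x\in\{-1,1\}^n$ with $\Phi(x)\le(1+\varepsilon)W$.*

*Proof.* Again normalize to $W=1$. Put $\eta=\varepsilon/10$ and $\Lambda=\ln(2m/\eta)$. We first replace $\Phi$ by a better-behaved instance $\Phi'$, and then round $\Phi'$.

**The instance $\Phi'$.** Call row $i$ *wide* if $\|c_i\|^2\ge100\Lambda$.

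- In a wide row, multiply the coefficients by $\theta_i=\sqrt\Lambda/\|c_i\|\le1/10$, and set the weight to $\eta/m$.
- In any other row, multiply the coefficients by $1-\eta/n$, and add $\eta/m$ to the weight.

The weight of $\Phi'$ is at most $1+\eta$. We claim that it suffices to find $x$ with $\Phi'(x)\le(1+\eta)^2$.

For such an $x$, the new product in a wide row is at most $2m/\eta=e^\Lambda$. Since $\ln(1+u)\ge u-u^2$ for $|u|\le1/2$, we get $\theta_i\langle c_i,x\rangle-\Lambda\le\Lambda$. Hence
$$\langle c_i,x\rangle\le2\sqrt\Lambda\,\|c_i\|\le\|c_i\|^2/5.$$
Using $1+u\le e^{u-u^2/4}$ on $[-1,1]$, the original product is at most $e^{-\|c_i\|^2/20}\le\eta$.

In the other rows, $(1-\eta/n)(1+cx_j)\le1+(1-\eta/n)cx_j$ for each coefficient $c$. So each original term is at most $(1-\eta)^{-1}$ times the new one. Altogether,
$$\Phi(x)\le\frac{(1+\eta)^2}{1-\eta}+\eta\le1+\varepsilon,$$
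which proves the claim.

From now on, $w_i$ and $c_{ij}$ refer to $\Phi'$. We have $w_i\ge\eta/m$, $\|c_i\|^2\le100\Lambda$ and $|c_{ij}|\le1-\eta/n$. By convexity, $-\ln(1-u)\le2u\ln(n/\eta)$ for $0\le u\le1-\eta/n$. Therefore
$$w_i^2\prod_j(1-c_{ij}^2)\ge4e^{-L},\qquad\text{where }L=2\Lambda+200\Lambda\ln(n/\eta).\tag{3}$$

**Tying variables together.** Let $d=\max(1,\lceil\log_2n\rceil)$. At the start of level $\ell=0,\dots,d-1$, we hold signs $\sigma\in\{-1,1\}^n$, initially all $1$. We restrict attention to points with $x_j=\sigma_jz_B$, where $B$ is the $\ell$-block of $j$ and the $z_B$ are free signs. On these points,
$$\Phi'(x)=\sum_iw_i\prod_B(1+c_{iB}z_B)$$
for current weights $w_i$ and coefficients $|c_{iB}|<1$.

For each $(\ell+1)$-block $D$ with halves $B,B'$, we will choose a sign $y_D$. We then substitute $z_B=z_D$ and $z_{B'}=y_Dz_D$, and multiply $\sigma$ by $y_D$ on $B'$.

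In a row meeting only one half, the coefficient changes at most in sign. In a row meeting both halves, write $c=c_{iB}$ and $c'=c_{iB'}$. For signs $y,z$, we have
$$(1+cz)(1+c'yz)=(1+cc'y)(1+c^*z),\qquad c^*=\frac{c+c'y}{1+cc'y}.$$
Thus the new weight of row $i$ is
$$w_i\prod_D(1+c_{iB}c_{iB'}y_D).\tag{4}$$
The sum of the new weights is a product instance in $y$. It has one entry for each gap of level $\ell$.

**The invariant.** Direct expansion gives
$$(1+cc'y)^2(1-c^{*2})=(1-c^2)(1-c'^2).$$
So $w_i^2\prod_B(1-c_{iB}^2)$ never changes. As long as the total weight is at most $2$, inequality (3) implies $\prod_B(1-c_{iB}^2)\ge e^{-L}$, and hence $\sum_Bc_{iB}^2\le L$. Each row of (4) then has mass at most $L$.

Choose $y$ by Lemma 4.1, with accuracy $\eta/(2d)$. By induction, the total weight stays at most $(1+\eta)e^{\eta/2}\le(1+\eta)^2\le2$.

After the last level, one free sign remains. The two values of $\Phi'$ average to the total weight, and we take the smaller.

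**Work and depth.** At level $\ell$, we pass to Lemma 4.1 only the rows and blocks that have a gap of that level. The other blocks get $y_D=1$. The sizes of these instances sum to $O(N')$.

To put them in sorted form, attach each gap to its right entry and stably sort both entry arrays by level. In the second array, the gaps of each level are then grouped by increasing block.

A run stores $c_{iB}\sigma_j$, where $j$ is its first variable. This value changes only when the run is joined, and $c_{iB}$ is recovered by reading $\sigma_j$. We store $\sigma$ as packed bits. Updating it at level $\ell$ costs $O(n/2^\ell+n/\log N+1)$, which is $O(n)$ over all levels. The routine is therefore linear. ∎

### 4.3 Arbitrary probabilities

*Proof of Theorem 1.3.* Extend each $f_{ij}$ affinely to $[0,1]$, so that $\Phi(p)=\mathbb E\Phi$. We round $p$ in stages, maintaining the value of every term. A term of value zero remains zero as fractional coordinates move, so it can be dropped. If $\Phi(p)=0$, we finish arbitrarily.

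Let $d_j$ be one plus the number of entries in column $j$. Let $D$ be the sum of $d_j$ over the fractional coordinates. Each stage will reduce $D$ to at most $3D/4$, so there are at most $R=\lceil\log_{4/3}N\rceil+1$ stages. Set $\eta=\varepsilon/(8R)$ and $\Lambda=2\ln(2/\eta)$.

A stage first rounds, one at a time, the fewer than $\Lambda^2$ fractional coordinates with $d_j>D/\Lambda^2$. Each goes to an endpoint that does not increase $\Phi$. This costs $O(d_j)$ work per coordinate.

For each remaining fractional coordinate, let $p_j+\delta_j$ be a nearest integer to $p_j$. We set $p'_j=p_j+x_j\delta_j$ for a sign $x_j$. Both choices stay in $[0,1]$, and $x_j=1$ makes the coordinate integral. Since the $f_{ij}$ are nonnegative and affine, $\Phi(p')$ is a product instance in $x$, of weight $\Phi(p)$.

Add the row
$$E(x)=\eta\,\Phi(p)\exp\Big(-\frac\Lambda D\sum_jd_jx_j\Big),$$
where the sum is over the remaining fractional coordinates. This is a product row because $e^{ax}=\cosh(a)(1+x\tanh a)$ for a sign $x$. Its weight is at most $2\eta\Phi(p)$, because $\sum_j(\Lambda d_j/D)^2\le1$ and $\cosh a\le e^{a^2/2}$.

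Apply Lemma 4.3 with accuracy $\eta$, leaving out the constant terms. We get
$$\Phi(p')+E(x)\le(1+4\eta)\Phi(p)\le2\Phi(p).$$
The resulting bound on $E(x)$ gives $-\sum_jd_jx_j\le D/2$. So the new value of $D$ is at most $\sum_jd_j(1-x_j)/2\le3D/4$.

Each stage works on an instance of size $O(D)$, extracted from the previous one. The total work is thus $O(N)$. The total loss is at most $(1+4\eta)^R\le1+\varepsilon$. ∎

*Proof of Theorems 1.1 and 1.2.* In both cases we build $2m$ product terms, each of expectation at most $1$. Theorem 1.3 with $\varepsilon=1/2$ then makes every term at most $3m$. Write $\Lambda=\ln(3m)$.

For Theorem 1.1, take $p_j=1/2$, $\chi=2q-\mathbf 1$ and $\lambda=\sqrt{2\Lambda}$. For each nonzero row, use the terms
$$\exp\big(\pm\lambda\langle a_i,\chi\rangle/\|a_i\|-\lambda^2/2\big).$$
We obtain $|\langle a_i,\chi\rangle|/\|a_i\|\le\Lambda/\lambda+\lambda/2=\sqrt{2\Lambda}$.

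For Theorem 1.2, rows with $\sigma_i=0$ have no error. For the others, Bernstein's estimate [BLM13, Chapter 2] states that
$$\ln\mathbb E\,e^{\pm\lambda\langle a_i,q-p\rangle}\le\frac{\lambda^2\sigma_i^2}{2(1-\lambda/3)}\qquad\text{for }0<\lambda<3.$$
Take $1/\lambda=1/3+\sigma_i/\sqrt{2\Lambda}$, and divide each exponential by the resulting bound on its expectation. We obtain
$$|\langle a_i,q-p\rangle|\le\frac\Lambda\lambda+\frac{\lambda\sigma_i^2}{2(1-\lambda/3)}=\sigma_i\sqrt{2\Lambda}+\frac\Lambda3.\qquad∎$$

## 5 Optimal discrepancy in polylogarithmic depth

In this section $A$ is as in Theorem 1.4, and $\Lambda=\ln(3m)$. For $x\in[-1,1]^n$, define the *activity* of row $i$ as
$$V_i(x)=\sum_ja_{ij}^2\psi(x_j).$$
Theorem 1.2, rescaled, rounds any chosen coordinates of $x$ to signs with $O(N)$ work. It changes $\langle a_i,x\rangle$ by at most
$$\Big(2\Lambda\sum_ja_{ij}^2\psi(x_j)^2\Big)^{1/2}+\Lambda,\tag{5}$$
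where the sum is over the chosen coordinates. Our goal is to lower all activities until this rounding is cheap.

### 5.1 Choosing one step

**Lemma 5.1.** *Let $b_1,\dots,b_h,v_1,\dots,v_r\in\mathbb R^k$ and $w_1,\dots,w_r\ge0$. Let $M\ge\max(h,r,k,2)$ and $K=\ln(36M)$. With $(h+r+k)^\omega\operatorname{poly}(\log M)$ work and $\operatorname{poly}(\log M)$ depth, we can find $u\in\mathbb R^k$ such that:*

- *(a) $|\langle b_i,u\rangle|\le M^{-3}\|b_i\|$ for all $i$;*
- *(b) $\|u\|_\infty\le K$, and $|\langle v_i,u\rangle|\le K\|v_i\|$ for all $i$;*
- *(c) $\sum_iw_i\langle v_i,u\rangle^2\le12\sum_iw_i\|v_i\|^2$;*
- *(d) at most $48h$ coordinates satisfy $|u_j|<1/2$.*

*The vector $-u$ has the same properties.*

*Proof.* Let $B$ have the nonzero vectors $b_i$, normalized to unit length, as its rows. Let $p$ be the least power of two with $p\ge M^8$. Using $O(\log M)$ squarings, compute
$$P=(I-B^{\mathsf T}B/M)^p.$$
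We have $0\preceq P\preceq I$. The matrix $I-P$ has rank at most $h$, so $\|I-P\|_F^2\le h$. Also
$$\|BP\|_{\rm op}^2\le\max_{t\ge0}te^{-2pt/M}\le M/p.$$
Hence $u=Pg$ satisfies (a) for every $g\in\{-1,1\}^k$.

To choose $g$, consider the nonzero vectors among the $Pv_i$, the $Pe_j$ and the $(I-P)e_j$. There are at most $3M$ of them. Give them weights $\pi_f$ equal to the sum of three probability distributions:

- the uniform distribution;
- the distribution on the $Pv_i$ proportional to $w_i\|Pv_i\|^2$;
- the distribution on the $(I-P)e_j$ proportional to $\|(I-P)e_j\|^2$.

Omit a distribution if its normalizing sum is zero.

Let $t_f=\langle f,g\rangle/\|f\|$. For random $g$, the expectation of $\sum_f\pi_f\cosh t_f$ is at most $3\sqrt e<5$. Theorem 1.3 with $\varepsilon=1/5$ finds $g$ for which this sum is at most $6$.

The uniform part gives $e^{|t_f|}\le36M$, which proves (b). Since $\cosh t\ge t^2/2$, the second part gives (c), and the third gives $\|g-u\|^2\le12h$. Every coordinate with $|u_j|<1/2$ contributes more than $1/4$ to $\|g-u\|^2$. This proves (d). ∎

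### 5.2 Reducing the number of variables

**Lemma 5.2.** *Let $s_0=\min(s,200m)$. Within the work and depth bounds of Theorem 1.4, we can find $x\in[-1,1]^n$ with at most $200m\Lambda$ fractional coordinates such that $V_i(x)\le s_0$ for all $i$ and $\|Ax\|_\infty=O(\sqrt{s_0}+\Lambda)$.*

*Proof.* Start at $x=0$ and let $\Psi=\sum_j\psi(x_j)$. Set $k=200m$, $M=200N$ and $\gamma=1/(3K)$, with $K$ as in Lemma 5.1.

**The walk.** While $\Psi>200m$, do the following. Divide the variables into $k$ consecutive, possibly empty, groups, each of total $\psi$-value at most $\Psi/k+1$. For this, cut where the prefix sums of $\psi(x_j)$ cross multiples of $\Psi/k$. Write $G(j)$ for the group of $j$.

Define $b_i\in\mathbb R^k$ by $b_{iG}=\sum_{j\in G}a_{ij}(1-x_j^2)$. Apply Lemma 5.1 to these $m$ vectors, with $r=0$. Choose the sign of $u$ so that $\sum_j\psi(x_j)x_ju_{G(j)}\ge0$, and update
$$x_j\leftarrow x_j+\gamma(1-x_j^2)u_{G(j)}.$$
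By (d), the groups with $|u_G|<1/2$ have total $\psi$-value at most $48m(\Psi/k+1)\le\Psi/2$. By Lemma 2.2, the step therefore reduces $\Psi$ to at most $(1-\gamma^2/32)\Psi$.

The walk stops after $O(\log^3N)$ steps. By (a), each step changes each $\langle a_i,x\rangle$ by at most $n/M^3$. So $\|Ax\|_\infty=O(1)$ at the end.

**Rounding.** We now have $\Psi\le200m$, and hence $V_i(x)\le s_0$. Round all coordinates with $\psi(x_j)\le1/\Lambda$. By (5), the error is at most $\sqrt{2s_0}+\Lambda$. No activity increases, and at most $200m\Lambda$ fractional coordinates remain.

**Work.** During the walk, $x$ is constant on the intervals of a partition of the variables, and each step adds at most $k$ breakpoints. We store only these $m\operatorname{poly}(\log N)$ intervals.

Compute the prefix sums of each row once, with $O(N)$ work. The sum of a row over an interval then takes two binary searches. The group boundaries can also be found by binary search. Thus a step costs $m^2\operatorname{poly}(\log N)$ work, plus one call to Lemma 5.1. Expanding $x$ at the end and rounding it add $O(N)$ work. ∎

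### 5.3 Halving the activities

**Lemma 5.3.** *Let $m$ exceed a sufficiently large absolute constant. Suppose that $x$ has $k\le m^2$ coordinates, all fractional, and that $V_i(x)\le s$ for all $i$, where $s\ge\sqrt m$. With $(m+k)^\omega\operatorname{poly}(\log m)$ work and $\operatorname{poly}(\log m)$ depth, we can find $x'\in(-1,1)^k$ such that, for all $i$,*
$$V_i(x')\le s/2\qquad\text{and}\qquad|\langle a_i,x'-x\rangle|=O\big(\sqrt{s\ln(2+m/s)}\big).$$

*Proof.* Set $M=m^2$, $K=\ln(36M)$, and
$$\lambda=\sqrt{\ln(2+m/s)},\qquad\gamma=\frac1{3K^2},\qquad T=\lceil32/\gamma^2\rceil.$$
Starting at $y=x$, we take $T$ steps $y_j\leftarrow y_j+\gamma(1-y_j^2)u_j$. Define
$$z_i=\langle a_i,y-x\rangle/\sqrt s,\qquad\Pi=\sum_i\cosh(\lambda z_i),\qquad H=\{i:|z_i|\ge410\lambda\}.$$
We show by induction that $V_i(y)\le s$ for all $i$, and that $\Pi\le m(1+12\lambda^2\gamma^2)^t$ after $t$ steps.

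**Choosing $u$.** Define vectors $b_i$ and $f_i$ by
$$b_{ij}=a_{ij}(1-y_j^2)/\sqrt s,\qquad f_{ij}=a_{ij}^2\psi(y_j)y_j.$$
Since $V_i(y)\le s$ and $|a_{ij}|\le1$, we have $\|b_i\|\le1$ and $\|f_i\|\le\sqrt s$. The step changes $z_i$ by $\gamma\langle b_i,u\rangle$.

Apply Lemma 5.1, using the $b_i$ with $i\in H$ for (a). For (b) and (c), use all the $b_i$, with weights $\cosh(\lambda z_i)$, and all the $f_i$, with weight zero. Choose the sign of $u$ so that $\sum_i\sinh(\lambda z_i)\langle b_i,u\rangle\le0$.

**The set $H$ stays small.** For $|\tau|\le1$,
$$\cosh(a+\tau)\le(1+\tau^2)\cosh a+\tau\sinh a.$$
By (b), this applies with $\tau=\lambda\gamma\langle b_i,u\rangle$. By (c) and our choice of sign, $\Pi$ grows by a factor of at most $1+12\lambda^2\gamma^2$.

Since $T\gamma^2\le33$, the bound on $\Pi$ never exceeds $me^{396\lambda^2}$. Therefore
$$|H|\le2me^{-14\lambda^2}=2m(2+m/s)^{-14}\le2^{-12}s.$$
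In particular, $48|H|\le s/8$.

**Activities decrease.** Let $V_i$ and $V_i^+$ be the activities before and after the step. Lemma 2.2, together with (b) and (d), gives
$$V_i^+\le V_i-\gamma\langle f_i,u\rangle-\frac{\gamma^2}4\sum_ja_{ij}^2\psi(y_j)u_j^2\le V_i+\gamma K\sqrt s-\frac{\gamma^2}{16}\Big(V_i-\frac s8\Big).$$
For large $m$ we have $\sqrt s\ge m^{1/4}\ge384K^3$, so $\gamma K\sqrt s\le\gamma^2s/128$. It follows that
$$V_i^+-s/4\le(1-\gamma^2/16)(V_i-s/4).$$
This completes the induction. After $T$ steps, $V_i\le s/4+\frac34e^{-2}s\le s/2$.

**Discrepancy.** A step changes $z_i$ by at most $\gamma K\le1$ if $i\notin H$, and by at most $M^{-3}\le1/T$ if $i\in H$. Hence $|z_i|\le410\lambda+2$ throughout. We return the final $y$. ∎

### 5.4 Wrapping up

*Proof of Theorem 1.4.* If $s\le\sqrt m$, Theorem 1.1 already gives the bound. Otherwise, apply Lemma 5.2. Here $s_0\ge\sqrt m$, so the error is $O(\sqrt{s_0})$. If $m$ is bounded by a constant, only $O(1)$ fractional coordinates remain, and we round them arbitrarily.

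For larger $m$, at most $200m\Lambda\le m^2$ fractional coordinates remain. Apply Lemma 5.3 to them with $s_t=2^{-t}s_0$, for $t=0,1,\dots$, as long as $s_t\ge\sqrt m$. There are $O(\log m)$ calls, each with $m^\omega\operatorname{poly}(\log m)$ work. Their total error is
$$\sum_{t\ge0}O\Big(\sqrt{2^{-t}s_0\big(t+\ln(2+m/s_0)\big)}\Big)=O\Big(\sqrt{s_0\ln(2+m/s_0)}\Big).$$

All activities are now at most $\sqrt m$. By (5), rounding the remaining coordinates adds error $O(m^{1/4}\sqrt{\log m})$. This is within the same bound, because $t\ln(2+m/t)$ is increasing in $t$ and $s_0\ge\sqrt m$.

Finally, $s_0\ln(2+m/s_0)=O(\min(s,m)\ln(2+m/s))$. ∎

## References

- [AC26] E. Anand, P. Chen. The Komlós problem in matrix-multiplication time. arXiv:2610.20995.
- [Ban10] N. Bansal. Constructive algorithms for discrepancy minimization. FOCS 2010.
- [BDH+91] P. Bhatt, K. Diks, T. Hagerup, V. Prasad, T. Radzik, S. Saxena. Improved deterministic parallel integer sorting. *Information and Computation*, 1991.
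- [BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
- [BR89] B. Berger, J. Rompel. Simulating $(\log^c n)$-wise independence in NC. FOCS 1989.
- [BS13] N. Bansal, J. Spencer. Deterministic discrepancy minimization. *Algorithmica*, 2013.
- [CHHL19] E. Chattopadhyay, P. Hatami, K. Hosseini, S. Lovett. Pseudorandom generators from polarizing random walks. *Theory of Computing*, 2019.
- [GFL26] S. Guo, E. X. Fang, J. Lu. Vector balancing in polynomial time. arXiv:2609.23540.
- [GG24] M. Ghaffari, C. Grunau. Work-efficient parallel derandomization II: Optimal concentrations via bootstrapping. STOC 2024; arXiv:2311.13771.
- [GG25] M. Ghaffari, C. Grunau. Towards true work-efficiency in parallel derandomization: MIS, maximal matching, and hitting set. FOCS 2025.
- [GGR23] M. Ghaffari, C. Grunau, V. Rozhoň. Work-efficient parallel derandomization I: Chernoff-like concentrations via pairwise independence. FOCS 2023.
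- [GH25] J. Giliberti, D. G. Harris. Improved parallel derandomization via finite automata with applications. ESA 2025.
- [GJ26] M. Ghaffari, C. Jiang. True work-efficiency in parallel derandomization. arXiv:2608.21987.
- [Har19] D. G. Harris. Deterministic parallel algorithms for bilinear objective functions. *Algorithmica*, 2019.
- [HM26] C. Hutton, A. Melrod. Truly work-efficient parallel deterministic $(\Delta+1)$-coloring and maximal independent set. arXiv:2608.08296.
- [JSS23] V. Jain, A. Sah, M. Sawhney. Spencer's theorem in nearly input-sparsity time. SODA 2023.
- [Li26] X. Li. Fast spectral signing for vector balancing. arXiv:2609.30044.
- [LM12] S. Lovett, R. Meka. Constructive discrepancy minimization by walking on the edges. FOCS 2012.
- [LRR17] A. Levy, H. Ramadas, T. Rothvoss. Deterministic discrepancy minimization via the multiplicative weight update method. IPCO 2017.
- [Lub88] M. Luby. Removing randomness in parallel computation without a processor penalty. FOCS 1988.
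- [MNN89] R. Motwani, J. Naor, M. Naor. The probabilistic method yields deterministic parallel algorithms. FOCS 1989.
- [MRS01] S. Mahajan, E. A. Ramos, K. V. Subrahmanyam. Solving some discrepancy problems in NC. *Algorithmica*, 2001.
- [Ope26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
- [Pas26] R. Pass. Matrix multiplication from polynomial packings: A constructive and elementary proof of $\omega\le9/4$. arXiv:2610.28627.
- [Rag86] P. Raghavan. Probabilistic construction of deterministic algorithms: Approximating packing integer programs. FOCS 1986.
- [Spe77] J. Spencer. Balancing games. *Journal of Combinatorial Theory, Series B*, 1977.
- [Spe85] J. Spencer. Six standard deviations suffice. *Transactions of the AMS*, 1985.
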